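\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb, amsfonts}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\Pbf{{\mathbf P}}
\def\Jcal{{\mathcal J}}
\def\Ncal{{\mathcal N}}
\def\Ocal{{\mathcal O}}
\def\Ucal{{\mathcal U}}
\def\ddc{dd^c}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Prob}{Prob}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Equidistribution of Subvarieties]{The Dinh--Sibony Conjecture on Berkovich Projective Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the non-archimedean form of the Dinh--Sibony equidistribution conjecture in every codimension. Let $f$ be an endomorphism of $\PP^N$ of degree $d\geq2$ over a complete, algebraically closed non-archimedean field whose characteristic does not divide $d$. If a subvariety of codimension $p$ meets the totally invariant subvarieties of $f$ properly, then its normalized iterated preimages converge on Berkovich projective space to the $p$-th power of the Green current. Nothing is assumed about the reduction of $f$, the residue characteristic, or fields of definition. As an application, we find the asymptotic height of the preimages of a subvariety over a function field.
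\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Let $f:\PP^N\to\PP^N$ be a morphism of degree $d\geq2$ over an algebraically closed field. A Zariski-closed set is totally invariant if it equals its preimage under $f$. We call the irreducible components of such sets, including $\PP^N$ itself, the \emph{exceptional varieties} of $f$.

Over $\CC$, Dinh and Sibony conjectured the following (\cite{DS} Conj.~1.4). If $H$ has pure codimension $p$ and meets every exceptional variety properly, then the currents $d^{-pn}[f^{n*}H]$ converge to $\deg(H)T^p$, where $T$ is the Green current of $f$. The cases $p=1$ and $p=N$ were settled through the work of Forn\ae ss--Sibony \cite{FS}, Briend--Duval \cite{BD}, Favre--Jonsson \cite{FJ} and Dinh--Sibony \cite{DS}. For rates of convergence and for intermediate codimensions over $\CC$, see \cite{Taflin}, \cite{Ahn} and the recent preprint \cite{Cycles}.

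The same question can be asked over a non-archimedean field $K$, on the Berkovich projective space $\Pbf^N_K$. There $T$ is the curvature of the canonical metric of $f$ on $\Ocal(1)$, and a cycle is tested by forming its Chambert-Loir measures \cite{CL} with respect to semipositive metrics. The earlier results concern points. Favre and Rivera-Letelier \cite{FRL} treated $N=1$. Gignac \cite{Gignac} conjectured the equidistribution of preimages of points in all dimensions. He proved it for maps of good reduction, in residue characteristic not dividing $d$, and for points whose reduction is not exceptional. For data defined over a number field one also has Yuan's theorem on small points \cite{Yuan}. Its variants for subvarieties of positive dimension test only against the canonical metric, and so they do not identify the limit current. We know of no earlier non-archimedean result which does this for an arbitrary $f$, even for curves in $\PP^2$.

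\begin{thm}\label{MainThm}
Let $K$ be an algebraically closed field, complete for a nontrivial non-archimedean absolute value. Let $f:\PP^N\to\PP^N$ be a morphism over $K$ of degree $d\geq2$, with $d\neq0$ in $K$. Let $1\leq p\leq N$, and let $H$ be an effective cycle of pure codimension $p$ such that, for each exceptional variety $E$, the set $H\cap E$ is empty or has codimension $p$ in $E$. Let $\Omega=c_1(\bar L_1)\wedge\dots\wedge c_1(\bar L_{N-p})$, where the $\bar L_a$ are ample line bundles on $\PP^N$ with continuous semipositive metrics. Then
\begin{equation*}
d^{-pn}\,\Omega\wedge[f^{n*}H]\longrightarrow\deg(H)\,\Omega\wedge T^p
\end{equation*}
weakly as measures on $\Pbf^N_K$.
\end{thm}

There are only finitely many exceptional varieties, so the hypothesis holds for a Zariski-general translate of any cycle. It holds for every cycle when $\PP^N$ is the only exceptional variety. It cannot be omitted, as one sees by taking $H$ inside a coordinate hyperplane and $f$ the $d$-th power map. The main content of the theorem is the case $\dim H>0$; for $p=N$ it is the statement predicted by Gignac for non-exceptional points of $\PP^N(K)$. We do not obtain a rate of convergence.

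\medskip

The proof compares $H$ with a generic translate lying at distance $\exp(-Ad^n)$ from it, where $A$ is a large constant. By Hensel's lemma, so small a translation has little effect on the $n$-th preimage. A generic translate at distance $1$, on the other hand, can be treated exactly. To pass from one scale to the other we must show that few points are carried by $f^n$ to within $\exp(-\epsilon d^n)$ of $H$. This is a statement of convergence in capacity, Theorem~\ref{CapThm}. The difficulty in proving it is that $H$ may pass through invariant subvarieties which are not exceptional, but along which the local degree of $f^n$ grows faster than $d^n$.

\medskip

The sections are arranged in the following order.
\begin{itemize}
\item $\S$~\ref{NotationSect} sets up notation, and $\S$~\ref{MeasureSect} collects what we need about measures and generic points.
\item $\S$~\ref{BranchSect} studies inverse branches of $f$, first algebraically and then analytically.
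\item $\S$~\ref{CapSect} proves convergence in capacity.
\item $\S$~\ref{ProofSect} deduces Theorem~\ref{MainThm}, and $\S$~\ref{HeightSect} applies it to heights.
\end{itemize}

\subsection{}\label{NotationSect} We keep $K$ and $f$ as in Theorem~\ref{MainThm}. After raising $|\cdot|$ to a power, we may assume that $\log|K^\times|$ contains the rational numbers. Numerical parameters such as $\epsilon,A,D,R$ are always rational. An \emph{extension} of $K$ is a complete, algebraically closed valued extension field. Points of varieties may have coordinates in any extension, and every point of a Berkovich space is represented in this way. We do not change notation when extending scalars. A measure defined over an extension is compared with one defined over $K$ by pushing it forward.

We write $\|\cdot\|$ for the largest absolute value of the entries of a vector or matrix, or of the coefficients of a polynomial. The word \emph{integral} means of norm at most $1$. For a homogeneous polynomial $P$ and points $x,y\in\PP^N$, put
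\begin{equation*}
\lambda_P(x)=\frac{|P(x)|}{\|x\|^{\deg P}},\qquad \dist(x,y)=\frac{\max_{a,b}|x_ay_b-x_by_a|}{\|x\|\,\|y\|}=\min_c\frac{\|x-cy\|}{\|x\|}.
\end{equation*}
If $P$ is integral, then $\lambda_P(x)\leq\max\{\lambda_P(y),\dist(x,y)\}$.

For a closed set $W\subset\PP^N$ defined over $K$, choose finitely many integral homogeneous polynomials $P$ of the same positive degree with common zero set $W$, and put $u_W=\log\max\lambda_P$. There are constants $M,C\geq1$ such that
\begin{equation}\label{Loj}
M\log\dist(x,W)-C\leq u_W(x)\leq\log\dist(x,W)
\end{equation}
over every extension, where $\dist(x,\emptyset)=1$. The first inequality is the \L ojasiewicz inequality. To see it for irreducible $W$, evaluate the normalized Chow form of $W$ at linear forms $S_ax$, where $\|x\|=1$ and the $S_a$ are integral alternating matrices with general reductions. The absolute value obtained is a product of $\deg W$ distances from $x$ to points of $W$. As a polynomial in the $S_a$, the expression has coefficients which vanish for $x\in W$, so the Nullstellensatz applies.

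We use Hensel's lemma in the following form. Let $\sigma$ be a system of $s$ integral polynomials, let $\Delta$ be an $s\times s$ minor of its Jacobian matrix, and let $x$ be an integral vector. If $\|\sigma(x)\|<|\Delta(x)|^2$, then $\sigma$ has a zero $x'$ with $\|x'-x\|\leq\|\sigma(x)\|/|\Delta(x)|$. If there are exactly $s$ variables, then $\sigma$ is injective on the open ball of radius $|\Delta(x)|$ about $x$.

\section{Measures and Generic Points}\label{MeasureSect}

\subsection{} Finitely many sections $s_a$ of a line bundle on a projective variety, without common zeros, define a metric on that bundle. We call its curvature $\ddc\log\max|s_a|$ a \emph{basic form}. A \emph{positive form} is a combination of basic forms with nonnegative rational coefficients, and $\theta\leq\theta'$ means that $\theta'-\theta$ is positive. A continuous function $u$ is \emph{$\theta$-psh} if $\theta+\ddc u$ is positive in this sense. The continuous semipositive metrics on an ample bundle are the uniform limits of metrics with positive curvature form.

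Let $Y$ be an effective cycle of dimension $k$, and let $\theta_1,\dots,\theta_k$ be positive forms. Then $\theta_1\wedge\dots\wedge\theta_k\wedge[Y]$ is a positive measure, supported on finitely many Berkovich points lying over the generic points of $Y$. We use the following standard properties; see \cite{CL}, \cite{CLD}, \cite{BE} $\S$~8 and \cite{BGM} $\S$~2.
\begin{itemize}
\item The measure is symmetric and multilinear, and its mass is the intersection number. It satisfies the projection formula and is compatible with extension of scalars.
\item (Locality.) Its restriction to an analytic open set depends only on that open set and the metrics on it, compatibly with analytic isomorphisms.
\item (Integration by parts.) Let $\Theta$ be the product of $[Y]$ with $k-1$ positive forms, let $u$ be $\theta$-psh, and let $\varphi$ be psh for some positive form. Then
\begin{equation}\label{CLN}
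\Big|\int u\,\ddc\varphi\wedge\Theta\Big|=\Big|\int\varphi\,\ddc u\wedge\Theta\Big|\leq2\sup|\varphi|\int\theta\wedge\Theta.
\end{equation}
By truncation, the bound also holds for $u=\log\lambda_P$ if $P$ vanishes on no component of $Y$.
\item (Comparison principle.) If $u$ and $w$ are $\theta$-psh, then
\begin{equation}\label{Comparison}
\int_{\{u<w\}}(\theta+\ddc w)^k\wedge[Y]\leq\int_{\{u<w\}}(\theta+\ddc u)^k\wedge[Y].
\end{equation}
\end{itemize}
The measures attached to continuous semipositive metrics are defined as weak limits.

Let $\omega=\ddc\log\|x\|$ be the standard form on $\PP^N$, so that $\omega^N$ is the Dirac measure at the Gauss point. Fix a lift $F$ of $f$ with integral coefficients, and put
\begin{equation*}
T_n=d^{-n}f^{n*}\omega=\omega+\ddc\gamma_n,\qquad\gamma_n(x)=d^{-n}\log\|F^n(x)\|-\log\|x\|.
\end{equation*}
The usual telescoping sum gives a constant $C_0$ with $-C_0\leq\gamma_n\leq0$ and $|\gamma_n-\gamma_m|\leq C_0d^{-m}$ for $n\geq m$. The Green current is $T=\omega+\ddc\gamma$, where $\gamma=\lim\gamma_n$.

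\subsection{} A finite family $c$ of integral elements of an extension is \emph{generic} over $K$ if its residues are algebraically independent over the residue field of $K$. In that case $|P(c)|=\|P\|$ for every polynomial $P$ over $K$. The family stays generic if its members are changed by elements of absolute value less than $1$. Any subfamily is generic over the smallest extension containing the other members. All the generic elements introduced in the course of one argument are understood to be jointly generic over $K$, so the order in which they are chosen does not matter.

A \emph{generic section} of the basic form $\ddc\log\max|s_a|$ is a sum $s=\sum c_as_a$ with generic coefficients. It satisfies $|s(x)|=\max|s_a(x)|$ at every point $x$ defined over the ground field.

\begin{lem}\label{SectionLem}
Let $s$ be a generic section of a basic form $\theta$. Let $Y$ be an effective $k$-cycle and $\Theta$ a product of $k-1$ positive forms, both defined over the ground field. Then $\theta\wedge\Theta\wedge[Y]=\Theta\wedge[Y\cdot\dv s]$.
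\end{lem}
\begin{proof}
We may take $Y$ irreducible, and it is enough to integrate model functions. Choose a model of $Y$ over the ground field on which such a function and all the metrics are determined. The integral on the left is the intersection number of a vertical divisor with the models of the line bundles. The $s_a$ generate the model belonging to $\theta$, so the reduction of $s$ vanishes on no component of the special fiber. The divisor of $s$ on the model is therefore horizontal, and cutting by it gives the integral on the right.
\end{proof}

Let $\Omega$ be a product of $N-k$ basic forms of positive degree on $\PP^N$. By a \emph{generic cycle of $\Omega$} we mean the $k$-cycle $Y$ cut out by generic sections of the factors. Lemma~\ref{SectionLem} allows us to replace $\Omega$ by $[Y]$ in any product whose other factors are defined over the ground field. The next two lemmas turn the disjointness of generic objects into lower bounds for distances.

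\begin{lem}\label{FarLem}
Let $Y$ be a generic cycle of $\Omega$. There is $c_\Omega>0$ such that $\dist(x,Z)\geq c_\Omega$ for all $x\in Y$ and all closed sets $Z$ of codimension greater than $k$ defined over $K$.
\end{lem}
\begin{proof}
We may suppose that each factor of $\Omega$ is given by integral polynomials $P_a$. Choose $c_\Omega$ with $\max_a\lambda_{P_a}\geq c_\Omega$ everywhere, for each factor. Suppose that $z\in Z$ has $\|z\|=1$ and $\dist(x,z)<c_\Omega$. Then each of the generic sections defining $Y$ satisfies $|\sum c_aP_a(z)|<\max|P_a(z)|$. We can make it vanish at $z$ by changing one coefficient by an element of absolute value less than $1$. The new coefficients are still algebraically independent over $K$. But $N-k>\dim Z$ generic members of base-point-free linear systems have no common zero on $Z$.
\end{proof}

Given $(N+1)\times(N+1)$ matrices $\xi_1,\dots,\xi_c$ with generic entries, and $(y,t)\in\PP^N\times\PP^c$ with $\|y\|=\|t\|=1$, put
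\begin{equation}\label{PhiDef}
\Phi(y,t)=(t_0+t_1\xi_1+\dots+t_c\xi_c)y,\qquad|t|_*=\max_{a\geq1}|t_a|.
\end{equation}
We write $\omega_y$ and $\omega_t$ for the standard forms of the two factors. If $c=0$, then $|t|_*=0$.

\begin{lem}\label{MotionLem}
Let $\Sigma\subset\PP^N\times\PP^c$ and $Z\subset\PP^N$ be closed sets defined over a field over which the $\xi_a$ are generic, with $\dim\Sigma\leq N$. Then $\|\Phi(y,t)\|=1$ on $\Sigma$, so that $\Phi:\Sigma\to\PP^N$ is a finite morphism with $\Phi^*\omega=\omega_y+\omega_t$. If $\dim\Sigma<\codim Z$, then on $\Sigma$ we have
\begin{equation*}
\dist(\Phi(y,t),Z)=\max\{\dist(y,Z),|t|_*\}.
\end{equation*}
\end{lem}
\begin{proof}
Let $\hat Z$ be either $\{0\}$ or, in the second situation, the affine cone over $Z$. In both cases $\codim\hat Z>\dim\Sigma$. We claim that $\|\Phi(y,t)-z\|\geq|t|_*$ for $z\in\hat Z$. If not, choose $a\geq1$ with $|t_a|=|t|_*>0$. By adding to $\xi_a$ a matrix of norm less than $1$, we can arrange that $\Phi(y,t)=z$, and the entries of the $\xi_a$ remain algebraically independent. For fixed $(y,t)$ with $|t|_*>0$, however, the map $\xi\mapsto\Phi(y,t)$ is affine and surjective. The triples $(y,t,\xi)$ with $(y,t)\in\Sigma$, $|t|_*>0$ and $\Phi(y,t)\in\hat Z$ therefore form a variety of dimension less than that of the space of all $\xi$. This contradiction proves the claim.

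Taking $z=0$ gives $\|\Phi(y,t)\|=1$ when $|t|_*=1$, and this is obvious when $|t|_*<1$. The claim then says that $\dist(\Phi(y,t),Z)\geq|t|_*$. Since $\dist(\Phi(y,t),y)\leq|t|_*$, the last assertion follows from the ultrametric inequality.
\end{proof}

\section{Inverse Branches}\label{BranchSect}

\subsection{} The map $f$ is finite and flat. It permutes the components of any totally invariant closed set, and $f^{-1}(f(E))=E$ for each exceptional variety $E$. The smallest totally invariant closed set containing a given irreducible set is thus the union of the images of a single exceptional variety, and it has pure dimension.

A \emph{random backward orbit} of $x\in\PP^N(K)$ is the Markov chain $x_0=x,x_1,x_2,\dots$ in which $x_{\ell+1}$ is chosen in $f^{-1}(x_\ell)$ with probability $d^{-N}$ times the local degree of $f$.

\begin{lem}\label{OrbitLem}
There are finitely many exceptional varieties. Let $x\in\PP^N(K)$, and let $E$ be the smallest totally invariant closed set containing $x$.
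\begin{itemize}
\item[(i)] If $Z$ is closed and $\dim Z<\dim E$, then $\liminf_j\Prob(x_j\in Z)=0$.
\item[(ii)] For each $\alpha>0$ there is $j$ such that, with probability at least $1-\alpha$, the following holds for all $\ell>j$: the set $E$ is smooth at $x_\ell$ and $x_{\ell-1}$, and $f|_E$ is \'etale at $x_\ell$.
\end{itemize}
\end{lem}
\begin{proof}
First let $E$ be the union of the images of any exceptional variety, of dimension $s$ and period $L$. On each component, $f^L$ has degree $d^{sL}$ and is therefore separable. It follows that the local degree of $f^L:\PP^N\to\PP^N$ at a general point of $E$ is $d^{(N-s)L}$. Choose a closed set $B\subset E$ of dimension less than $s$ such that, for $y\in E\setminus B$, the set $E$ is smooth at $y$ and $f(y)$, the map $f|_E$ is \'etale at $y$, and the local degree of $f$ at $y$ has its generic value on that component.

A path $x_0,\dots,x_\ell$ in $E$ with $x_1,\dots,x_{\ell-1}\notin B$ then has probability $O(d^{-s\ell})$. By B\'ezout's theorem, a fiber of $f^\ell$ has $O(d^{(s-1)\ell})$ points in $B$. So the first visit to $B$ after time $0$ occurs at time $\ell$ with probability $O(d^{-\ell})$. Putting $B_m=f(B)\cup\dots\cup f^m(B)$, we obtain
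\begin{equation}\label{Visit}
\Prob(x_\ell\in B\text{ for some }\ell\geq1)\leq Cd^{-m}\qquad(x_0\in E\setminus B_m).
\end{equation}

Fix $m$ with $Cd^{-m}\leq1/2$. A point of $E\setminus B_m$ has at least a constant times $d^{s\ell}$ distinct preimages under $f^\ell$. A point of a totally invariant closed set of dimension less than $s$ has only $O(d^{(s-1)\ell})$. All such subsets of $E$ therefore lie in $B_m$. The closure of their union has dimension less than $s$, and it is totally invariant because $f$ is open. Finiteness follows by descending induction, starting from $E=\PP^N$.

Now let $x$ and $E$ be as in the statement. For constructible $Z$, let $\nu(Z)$ be the limit of $n^{-1}\sum_{j<n}\Prob(x_j\in Z)$ along a fixed nonprincipal ultrafilter. Then $\nu$ is finitely additive and $\nu(f^{-1}Z)=\nu(Z)$. Let $s'$ be the least dimension of a closed set with $\nu>0$. Distinct irreducible sets of dimension $s'$ meet in null sets, so $\nu$ attains a maximum among them, on finitely many. These are permuted by $f$, and so one of them satisfies $f^{L'}(Z)=Z$ for some $L'\geq1$.

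Suppose that $f^{-L'}(Z)\neq Z$. Then a general point of $Z$ has a preimage under $f^{L'}$ outside $Z$. As $x_{j+L'}\in Z$ forces $x_j\in Z$, this gives $\nu(Z)\leq(1-d^{-NL'})\nu(Z)$, which is absurd. Hence $Z$ is exceptional. One of its images contains $x$, so $s'\geq\dim E$. This proves (i).

For (ii), choose $m$ with $Cd^{-m}\leq\alpha/2$. Use (i) to choose $j$ with $\Prob(x_j\in B_m)\leq\alpha/2$, and apply (\ref{Visit}) starting from $x_j$.
\end{proof}

Let $0\leq k\leq N-1$. A closed set $W$ is \emph{$k$-admissible} if, for every exceptional variety $E$, the set $W\cap E$ is empty or has codimension greater than $k$ in $E$. This property passes to closed subsets and to preimages under $f$. The hypothesis of Theorem~\ref{MainThm} says that $H$ is $(p-1)$-admissible.

Suppose that $W$ is irreducible, $k$-admissible and of codimension $r$. Let $Q_1,\dots,Q_r$ be general integral polynomials of the same large degree in its ideal. Away from $W$ they cut each of the finitely many exceptional varieties properly. Hence $\dv Q_1\cdots\dv Q_r$ is a $k$-admissible cycle of codimension $r$, in which $W$ has multiplicity one. We call it an \emph{admissible complete intersection through $W$}.

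The \emph{weight} of a component $W'$ of $f^{-i}(W)$ is the proportion of the degree $d^{ri}\deg W$ of the cycle $f^{i*}W$ which is contributed by $W'$. For a general point $x\in W$ it equals $\Prob(x_i\in W')$, and these events are disjoint.

\begin{prop}\label{BranchProp}
Let $W$ be irreducible and $k$-admissible, and let $\alpha>0$. There are an integer $j$ and a finite set $\mathcal H$ of integral homogeneous polynomials vanishing on $f^{-j}(W)$ with the following property. For each $i>j$ there is a set $S$ of components of $f^{-i}(W)$, of total weight at most $\alpha$, such that on every other component the Jacobian matrix of the polynomials $h\circ F^{i-j}$, $h\in\mathcal H$, has generic rank at least $k+1$.
\end{prop}
\begin{proof}
Let $E$ be the smallest totally invariant closed set containing $W$. Then $\dim E-\dim W\geq k+1$. Since $K$ is uncountable, we can choose $x\in W(K)$ so general that $E$ is also the smallest such set containing $x$, that all weights are computed by the backward orbit of $x$, and that each $x_\ell$ is a smooth point of the reduced set $f^{-\ell}(W)$. Take $j$ from Lemma~\ref{OrbitLem}(ii), and let $\mathcal H$ generate the ideal of $f^{-j}(W)$.

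Consider an orbit with the property stated in that lemma. The differentials of the members of $\mathcal H$, restricted to the tangent space of $E$ at $x_j$, span a space of dimension $\dim E-\dim W$. As $f^{i-j}|_E$ is \'etale at $x_i$, the Jacobian matrix has rank at least $k+1$ at $x_i$. The components on which the generic rank is smaller therefore have total weight at most $\alpha$.
\end{proof}

\subsection{} Let $J$ be the Jacobian determinant of $F$. It is nonzero, because the degree $d^{N+1}$ of $F$ is nonzero in $K$. Define
\begin{equation*}
\Jcal_n=\sum_{\ell=0}^{n-1}\log\lambda_J\circ f^\ell,\qquad G_n(R)=\{x\in\Pbf^N_K\mid\Jcal_n(x)>-R/4\}.
\end{equation*}
Note that $\lambda_{J\circ F^\ell}\leq\lambda_J\circ f^\ell\leq1$. Since $f$ is surjective and $\gamma_\ell\geq-C_0$, we have $\log\|J\circ F^\ell\|\geq-Cd^\ell$, and the left side is the integral of $\log\lambda_{J\circ F^\ell}$ against $\omega^N$. Applying (\ref{CLN}) $N$ times, we find that
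\begin{equation}\label{JacInt}
\int-\log\lambda_{J\circ F^\ell}\,d\mu\leq Cd^\ell
\end{equation}
whenever $\mu$ is a product of $N$ positive forms $a\omega+\ddc\varphi$. Here $C$ depends only on $f$ and on a bound for the numbers $a$ and $\sup|\varphi|$.

\begin{lem}\label{HenselLem}
Let $A\geq1$ and $R=Ad^n$. For all sufficiently large $n$ the following hold over any extension.
\begin{itemize}
\item[(i)] If $x\in G_n(R)$ and $\dist(y,f^n(x))\leq e^{-R}$, then there is a unique $x'$ with $f^n(x')=y$ and $\dist(x,x')<e^{-R/2}$.
\item[(ii)] If $g$ is a matrix with $\|g-1\|\leq e^{-R}$, then there is an analytic automorphism $\psi$ of $G_n(R)$ with $f^n\circ\psi=g\circ f^n$ and $\dist(\psi(x),x)<e^{-R/2}$.
\end{itemize}
Any given basic form on $\PP^N$ is preserved by $\psi$ once $n$ is large enough.
\end{lem}
\begin{proof}
Choose $0<c_1<1$ with $\|F(x)\|\geq c_1\|x\|^d$. Then $f$ is $c_1^{-1}$-Lipschitz. If $\dist(y,f(x))=\eta<\lambda_J(x)^2$, then Hensel's lemma for $F$ gives a preimage of $y$ within $\eta/\lambda_J(x)$ of $x$. Moreover, $f$ is injective on the open ball of radius $c_1|d|^2\lambda_J(x)$ about $x$. Indeed, suppose that $x'$ and $x''$ are vectors within $\rho<c_1|d|^2\lambda_J(x)$ of the unit vector $x$, and that $F(x')=bF(x'')$. Then $|b-1|\leq\rho/c_1$, so $b=b_1^d$ with $|b_1-1|\leq\rho/(c_1|d|)$. The injectivity of $F$ near $x$ gives $x'=b_1x''$.

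In (i), apply the existence statement $n$ times, working backward along the orbit of $x$. All distances which occur are at most $e^{-R-\Jcal_n(x)}<e^{-3R/4}$, while each $\lambda_J(f^\ell(x))^2$ exceeds $e^{-R/2}$. This produces $x'$. For large $n$ we have $c_1^{-n}e^{-R/2}<c_1|d|^2e^{-R/4}$. So on the open ball of radius $e^{-R/2}$ about $x$, the map $f^n$ is injective and \'etale and $\Jcal_n$ is constant. This proves (i).

For (ii), consider the open subset of the analytification of $\{(x,x')\mid f^n(x')=gf^n(x)\}$ on which $x\in G_n(R)$ and $\dist(x,x')<e^{-R/2}$. Both of its projections to $G_n(R)$ are \'etale. By (i), applied with $g$ and $g^{-1}$, they are bijective on points over every extension. They are therefore isomorphisms, and they define $\psi$. Finally, on $\{|x_b|>\|x\|/2\}$ a basic form has a potential $\log\max_a|P_a(x/x_b)|$. This function is unchanged when $x$ moves by less than a constant depending only on the $P_a$.
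\end{proof}

\noindent
{\em Remark.} The count leading to (\ref{Visit}) follows Briend--Duval \cite{BD}. The finiteness assertion and part (i) of Lemma~\ref{OrbitLem} are close to results of Dinh--Sibony \cite{DS} and Gignac \cite{Gignac}, and the use of limit measures for the Zariski topology follows the latter paper. Discarding the set where the Jacobian of $f^n$ is smaller than $\exp(-Ad^n)$ is a device from the complex theory of hypersurfaces; see \cite{FS} and \cite{Guedj}.

\section{Convergence in Capacity}\label{CapSect}

\subsection{} Let $0\leq k\leq N-1$, and let $\Omega$ be a product of $N-k$ basic forms of positive degree on $\PP^N$. For a subset $U$ of $\Pbf^N_K$, define
\begin{equation*}
\Capa_n(U)=\sup_\varphi\ d^{-kn}\int_Uf^{n*}(\omega+\ddc\varphi)^k\wedge\Omega,
\end{equation*}
where $\varphi$ runs over the $\omega$-psh functions with $-d^n\leq\varphi\leq0$. This set function is increasing and subadditive. By (\ref{JacInt}) and Markov's inequality,
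\begin{equation}\label{BadCap}
\Capa_n\big(\Pbf^N_K\setminus G_n(Ad^n)\big)\leq C/A,
\end{equation}
where $C$ depends only on $f$ and $\Omega$. We also have
\begin{equation}\label{Shift}
\Capa_{m+i}\leq2^k\Capa_m\qquad(d^m\geq C_0),
\end{equation}
because $f^{i*}(\omega+\ddc\varphi)\leq2d^i(\omega+\ddc\varphi')$ with $\varphi'=\frac12(\gamma_i+d^{-i}\varphi\circ f^i)$.

For a closed set $W$, put $W_n(\epsilon)=\{u_W\circ f^n<-\epsilon d^n\}$. We say that $W$ is \emph{$k$-negligible} if $\Capa_n(W_n(\epsilon))\to0$ for every $\epsilon>0$ and every $\Omega$. By (\ref{Loj}) this does not depend on the choice of $u_W$, and it is preserved by finite unions.

Let $Y$ be a generic cycle of $\Omega$, and put $Y_n=f^n_*Y$, a cycle of degree $d^{kn}\deg Y$. If $k\geq1$, let $Y_n^\flat$ be its intersection with a generic hyperplane. The following lemma shows that negligibility survives when extra parameters and extensions of scalars are allowed.

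\begin{lem}\label{ProductLem}
Let $Z$ be a closed set defined over $K$. Suppose either that $Z$ is $k$-negligible and $Y_n'=Y_n$, or that $k\geq1$, $Z$ is $(k-1)$-negligible and $Y'_n=Y_n^\flat$. Put $k'=\dim Y_n'$, and fix $c\geq0$ and $b,\epsilon>0$. For each $n$ let $\Xi_n=b(\omega_y+\omega_t)+\ddc\varphi_n$ be a positive form on $Y_n'\times\PP^c$, defined over any extension, with $-bd^n\leq\varphi_n\leq0$. Then the measure $\Xi_n^{k'+c}\wedge[Y_n'\times\PP^c]$ gives mass $o(d^{kn})$ to the set
\begin{equation*}
\{u_Z(y)<-\epsilon d^n,\ \log|t|_*<-\epsilon d^n\}.
\end{equation*}
\end{lem}
\begin{proof}
Put $R=\epsilon d^n$ and $\theta_n=a\omega+\ddc\max\{u_Z,-R\}$, where $a$ is the degree of the polynomials defining $u_Z$. We first show that
\begin{equation}\label{Small}
\int_{\{u_Z<-R/2\}}\theta_n^{k'}\wedge[Y_n']=o(d^{kn}).
\end{equation}
In the first case this follows from Lemma~\ref{SectionLem} and the definition. In the second case, let
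\begin{equation*}
\chi=\tfrac4R\big(\max\{u_Z,-R/4\}-\max\{u_Z,-R/2\}\big)\circ f^n.
\end{equation*}
The integral in (\ref{Small}), divided by $d^{kn}$, is at most $\int\chi\,(d^{-n}f^{n*}\theta_n)^{k-1}\wedge T_n\wedge\Omega$. The function $\chi$ is a difference of two $(4a/\epsilon)T_n$-psh functions. By (\ref{CLN}), replacing $T_n$ by $T_m$, with $m\leq n$, changes the last integral by $O(d^{-m})$. For fixed $m$ the new integral tends to $0$, since $Z$ is $(k-1)$-negligible and $\chi$ vanishes outside $Z_n(\epsilon/4)$. This proves (\ref{Small}).

Now put $\eta=\min\{1,\epsilon/4\}/b$ and
\begin{equation*}
v=\max\{u_Z(y),-R\}+\max\{\log|t|_*,-R\},\qquad w=\eta\varphi_n-3R/2.
\end{equation*}
Both functions are $(a\omega_y+\omega_t)$-psh. On the set in the statement we have $v=-2R<w$, and $\{v<w\}\subset\{u_Z(y)<-R/2\}$. By (\ref{Comparison}), the mass in question is at most $\eta^{-k'-c}\binom{k'+c}{c}$ times the integral in (\ref{Small}).
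\end{proof}

\subsection{} We come to the central step of the argument.

\begin{thm}\label{CapThm}
Every $k$-admissible closed set is $k$-negligible.
\end{thm}
\begin{proof}
We use induction on $k$ and, for fixed $k$, on the dimension of the set $W$. The empty set is negligible, so we may assume that $W$ is irreducible, of codimension $r>k$. Fix $\Omega$ and $\epsilon$. We will show that for all $A\geq1$ and $\alpha>0$,
\begin{equation}\label{Goal}
\limsup_n\Capa_n(W_n(\epsilon))\leq C(A^{-1}+\alpha A^{r-k}),
\end{equation}
with $C$ independent of $A$ and $\alpha$. Letting $\alpha\to0$ and then $A\to\infty$ gives the theorem.

\medskip
\emph{Step 1: Decomposition.} Take $j$ and $\mathcal H$ from Proposition~\ref{BranchProp}. By (\ref{Loj}) there is $M$ with $\log\lambda_h\leq M^{-1}u_W\circ f^j+O(1)$ for $h\in\mathcal H$. Fix $i>j$ so large that $\delta=d^i$ satisfies
\begin{equation*}
\epsilon\delta\geq8,\qquad\epsilon\delta/M>A+2,
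\end{equation*}
and let $S$ be the corresponding set of components of $f^{-i}(W)$. In what follows $m$ is large in terms of all these choices. Put $R=Ad^m$, $G=G_m(R)$ and $U=W_{m+i}(\epsilon)$. By (\ref{Shift}) it is enough to bound $\Capa_m(U)$. Consider one of the measures
\begin{equation*}
\mu=d^{-km}f^{m*}\theta^k\wedge\Omega,\qquad\theta=\omega+\ddc\varphi,\qquad-d^m\leq\varphi\leq0.
\end{equation*}
All estimates for $\mu$ will be uniform in $\varphi$.

Let $Q_1,\dots,Q_r$, of degree $a$, define an admissible complete intersection through $W$. We may assume that they were among the polynomials chosen to define $u_W$. The polynomials $Q_\ell\circ F^i$ define a $k$-admissible set $Z$ of pure codimension $r$. We use them to define $u=u_Z$, so that $u\leq u_W\circ f^i$.

These polynomials generate an unmixed ideal, which we write as $\mathfrak a\cap\mathfrak b$. Here $\mathfrak a$ is the intersection of the primary components belonging to members of $S$, and $\mathfrak b$ is the intersection of the others. Choose integral homogeneous polynomials $P_0\in\mathfrak a$ and $P_1\in\mathfrak b$ such that $P_0$ vanishes identically on no component of $Z$ outside $S$, and $P_1$ on no member of $S$. Then
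\begin{equation}\label{Separate}
\log\lambda_{P_0}+\log\lambda_{P_1}\leq u+O(1),\qquad\dim\big(Z\cap\{P_0=P_1=0\}\big)<\dim Z.
\end{equation}

To each component $W'$ of $f^{-i}(W)$ we attach an integral polynomial $\Delta_{W'}$ which does not vanish identically on it. If $W'\in S$, we take $P_1$. Otherwise we take a $(k+1)\times(k+1)$ minor provided by Proposition~\ref{BranchProp}. The union $B$ of the sets $W'\cap\{\Delta_{W'}=0\}$ is $k$-admissible and has dimension less than $\dim W$. By induction it is $k$-negligible.

If $x\in U$, then by (\ref{Loj}) there is a component $W'$ with $u_{W'}(f^m(x))<-\epsilon_1d^m$, where $\epsilon_1>0$ does not depend on $m$. Also $\max\{u_{W'},\log\lambda_{\Delta_{W'}}\}\geq M_1u_B-O(1)$ for some $M_1$. Fix $\eta>0$ with $M_1\eta<\min\{1,\epsilon_1\}$. Then every $x\in U\setminus B_m(\eta)$ satisfies
\begin{equation}\label{MinorBig}
\log\lambda_{\Delta_{W'}}(f^m(x))\geq-d^m
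\end{equation}
for some $W'$. Let $U'$ be the set of $x\in U\cap G$ which satisfy (\ref{MinorBig}) for some $W'\in S$, and define $U''$ in the same way with $W'\notin S$. By (\ref{BadCap}),
\begin{equation}\label{Split}
\mu(U)\leq C/A+o(1)+\mu(U')+\mu(U'').
\end{equation}

\medskip
\emph{Step 2: $\mu(U'')=0$.} Let $x\in U''$ and $y=f^m(x)$, and let $W'\notin S$ satisfy (\ref{MinorBig}). Let $\sigma$ be the system of $k+1$ polynomials $h\circ F^{i-j}$ from which $\Delta_{W'}$ is formed. By the choice of $i$, each of them has $\log\lambda_{h\circ F^{i-j}}(y)<-(A+2)d^m$. Hensel's lemma gives a zero $y'$ of $\sigma$ with $\log\dist(y,y')<-(A+1)d^m$, and then $\Delta_{W'}(y')\neq0$. Thus $y'$ lies on the closure $Z'$ of $\{\sigma=0,\ \Delta_{W'}\neq0\}$, which is defined over $K$ and has codimension $k+1$. By Lemma~\ref{HenselLem}(i),
\begin{equation*}
\dist(x,f^{-m}(Z'))<e^{-R/2}<c_\Omega.
\end{equation*}
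By Lemma~\ref{FarLem}, $x$ is not a point of the generic cycle $Y$. Since $\mu$ is the image of a measure on $Y$, we get $\mu(U'')=0$.

\medskip
\emph{Step 3: Thickening.} To bound $\mu(U')$, we enlarge $Y_m$ to a cycle whose dimension is complementary to that of $Z$. Put $c=r-k$ and $X=Y_m\times\PP^c$, and let $\Phi:X\to\PP^N$ be the morphism (\ref{PhiDef}). Integrals in this step and the next are taken against $[X]$ unless another cycle is shown. Put
\begin{equation*}
\tau=\max\{\log|t|_*,-R\},\qquad V=\{u<-\epsilon\delta d^m,\ \log\lambda_{P_1}\geq-d^m\}\subset\Pbf^N_K.
\end{equation*}
Then $U'\subset G\cap f^{-m}(V)$.

The form $\omega_t+\ddc\tau$ is basic, and $c$ generic sections of it meet in a single point $(1:t_1:\dots:t_c)$, with $|t|_*=e^{-R}$. Let $g=1+\sum t_\ell\xi_\ell$ for this point. By Lemma~\ref{SectionLem}, applied to these sections and to those defining $Y$, the mass of $\Phi^{-1}(V)$ for $\Phi^*\theta^k\wedge(\omega_t+\ddc\tau)^c$ equals the mass of $(gf^m)^{-1}(V)$ for $(gf^m)^*\theta^k\wedge\Omega$. On $G$ we have $gf^m=f^m\circ\psi$, where $\psi$ is the automorphism of Lemma~\ref{HenselLem}, and $\psi$ preserves $\Omega$. By locality,
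\begin{equation}\label{Lower}
\int_{\Phi^{-1}(V)}\Phi^*\theta^k\wedge(\omega_t+\ddc\tau)^c\geq d^{km}\mu(U').
\end{equation}

Define a function $w$ and a set $\Ucal$ on the analytification of $X$ by
\begin{equation*}
w=2\log\lambda_{P_1}\circ\Phi+\frac{\epsilon\delta}4\Big(\varphi\circ\Phi+\frac\tau A-d^m\Big),\qquad\Ucal=\{u\circ\Phi<w\}.
\end{equation*}
Since $\epsilon\delta\geq8$, we have
\begin{equation}\label{Sandwich}
\Phi^{-1}(V)\subset\Ucal\subset\{u\circ\Phi<2\log\lambda_{P_1}\circ\Phi-2d^m\}.
\end{equation}
Together with (\ref{Separate}), this shows that $\lambda_{P_1}\geq\max\{\lambda_{P_0},e^u\}$ on $\Phi(\Ucal)$. Now $Y_m$ does not meet $Z$. By Lemma~\ref{MotionLem} and (\ref{Separate}), the image $\Phi(X)$ therefore does not meet $Z\cap\{P_0=P_1=0\}$. By compactness, $\lambda_{P_1}\circ\Phi$ has a positive lower bound on $\Ucal$, which may depend on $m$.

For $D>0$ put $u_D=\max\{u,-D\}$, and let $w_D$ be obtained from $w$ by replacing $\log\lambda_{P_1}$ with $\max\{\log\lambda_{P_1},-D\}$. The lower bound just found shows that $\Ucal=\{u_D\circ\Phi<w_D\}$ for all large $D$. Put
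\begin{equation*}
\theta_D=a\delta\omega+\ddc u_D,\qquad\Theta=\Big(2\deg P_1+\frac{\epsilon\delta}4\Big)(\omega_y+\omega_t)+\frac{\epsilon\delta}{4A}\omega_t.
\end{equation*}
As $\Phi^*\omega=\omega_y+\omega_t$, both $u_D\circ\Phi$ and $w_D$ are $(a\delta\Phi^*\omega+\Theta)$-psh, and
\begin{equation*}
\Theta+\ddc w_D\geq\frac{\epsilon\delta}4\Phi^*\theta+\frac{\epsilon\delta}{4A}(\omega_t+\ddc\tau).
\end{equation*}
The comparison principle, with (\ref{Lower}) and (\ref{Sandwich}), gives
\begin{equation}\label{Key}
\begin{split}
\Big(\frac{\epsilon\delta}4\Big)^rA^{-c}d^{km}\mu(U')&\leq\int_\Ucal(\Phi^*\theta_D+\Theta)^r\\
&\leq\int_\Ucal\Phi^*\theta_D^r+r\int_{\{u\circ\Phi<-d^m\}}\Theta\wedge(\Phi^*\theta_D+\Theta)^{r-1}.
\end{split}
\end{equation}

\medskip
\emph{Step 4: The two terms of} (\ref{Key}). The second term does not depend on $D\geq2d^m$. Indeed, the total mass is fixed, and by locality so is the measure on $\{u\circ\Phi>-2d^m\}$. We compute it with $D=2d^m$. The form $\Theta$ is a combination of $\omega_t$ and $\omega_y$ with coefficients independent of $m$, and we replace each of these by a generic section.

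The factor $\omega_t$ leads to the cycle $Y_m\times\Pi$, where $\Pi\subset\PP^c$ is a generic hyperplane. This cycle has dimension $r-1$, and $|t|_*=1$ on it. By Lemma~\ref{MotionLem} and (\ref{Loj}), $u\circ\Phi$ is bounded there independently of $m$, so the contribution is zero for large $m$.

The factor $\omega_y$ contributes nothing if $k=0$. Otherwise it leads to $Y_m^\flat\times\PP^c$, which also has dimension $r-1$. By Lemma~\ref{MotionLem} and (\ref{Loj}), on this cycle the inequality $u\circ\Phi<-d^m$ implies that $u(y)$ and $\log|t|_*$ are both less than $-\epsilon_2d^m$, for a fixed $\epsilon_2>0$. The set $Z$ is $(k-1)$-negligible by induction on $k$. By Lemma~\ref{ProductLem}, the second term of (\ref{Key}) is therefore $o(d^{km})$. It does not involve $\varphi$.

For the first term, note that by Lemma~\ref{MotionLem} the set $\Phi^{-1}(Z)$ misses the divisors just considered, whose sum is ample. So $\Phi_*X$ meets $Z$ in finitely many points. The form $\theta_D$ is defined by the $Q_\ell\circ F^i$ and by the polynomials $\kappa x_b^{a\delta}$, where $|\kappa|=e^{-D}$. Let $D\to\infty$ with $m$ fixed. By Lemma~\ref{SectionLem} and the continuity of roots, the measures $\theta_D^r\wedge[\Phi_*X]$ converge weakly to the zero-cycle
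\begin{equation*}
\Phi_*X\cdot f^{i*}(\dv Q_1\cdots\dv Q_r).
\end{equation*}
The polynomial $P_1$ has no zero on the closure of $\Phi(\Ucal)$, and it vanishes on all components of $Z$ outside $S$. Hence only the members of $S$ contribute to the mass on that closure. Counted with multiplicity, they have degree at most $\alpha\delta^r\deg W$. B\'ezout's theorem gives
\begin{equation*}
\limsup_{D\to\infty}\int_\Ucal\Phi^*\theta_D^r\leq\alpha\delta^r\deg W\cdot\binom rk d^{km}\deg Y.
\end{equation*}
The factors $\delta^r$ cancel in (\ref{Key}). Thus $\mu(U')\leq C\alpha A^{c}+o(1)$, where $C$ depends only on $N$, $\epsilon$, $\deg W$ and $\deg Y$. With (\ref{Split}) and Step 2, this proves (\ref{Goal}).
\end{proof}

\noindent
{\em Remark.} The capacity and its use together with the comparison principle are modeled on Bedford--Taylor \cite{BT}. Steps 3 and 4 play the part of Teissier's inequalities for mixed multiplicities \cite{Teissier}: they bound a mass in dimension $k$ by an intersection number in dimension $r$. This is why we need to know only the total weight of the components in $S$, and nothing about the singularities of $f^i$ along them.

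\section{The Equidistribution Theorem}\label{ProofSect}

\subsection{}\label{IncidenceSect} We begin the proof of Theorem~\ref{MainThm} with some reductions. We may assume that $H$ is irreducible. All the measures in the theorem have the same mass. By Petsche's criterion (\cite{Petsche} $\S$~3), weak convergence of such measures can be tested on the functions $\lambda_P$ with $\|P\|=1$. Each $\lambda_P$ is a uniform limit of linear combinations of constants and functions
\begin{equation}\label{Test}
\varphi=\max\{\log\lambda_P,-D\},
\end{equation}
so we need only test on these. By (\ref{CLN}) and approximation of the metrics, we may also assume that $\Omega$ is a product of $N-p$ basic forms of positive degree. Let $V$ now denote a generic cycle of $\Omega$, which has dimension $p$, and put $k=p-1$.

For an invertible matrix $g$, put
\begin{equation*}
\sigma_n(g)=d^{-pn}\,\Omega\wedge[f^{n*}g^*H].
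\end{equation*}
Let $\xi$ be a generic matrix, and put $g_\kappa=1+\kappa\xi$ for $\kappa\in K$ with $|\kappa|\leq1$. We want the limit of $\sigma_n(g_0)$. We will compute $\sigma_n(g_1)$, and compare both measures with $\sigma_n(g_\kappa)$ for $|\kappa|=\exp(-Ad^n)$.

Let $\hat H$ be the affine cone over $H$. Let $I$ be the variety of pairs $(y,g)$, with $y\in\PP^N$ and $g$ any matrix, such that $gy\in\hat H$. It is a locally trivial fibration over $\PP^N$. Given an effective $k$-cycle $Y$, pull it back to $I$ and push it forward to the space of matrices. The result is the divisor of a homogeneous polynomial $\Psi_Y$, which we normalize by $\|\Psi_Y\|=1$. If $\Psi_Y(g)=0$, then $gy\in\hat H$ for some $y\in Y$. In the product of $\PP^N$ with the projective space of matrices, the class of $I$ is $\deg H$ times the $p$-th power of the class of $\Ocal(1,1)$. Hence $\Psi_Y$ has degree $p\deg H\deg Y$. Since $\xi$ is generic, we deduce that
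\begin{equation}\label{PsiBound}
p\deg H\deg Y\cdot\log|\kappa|\leq\log|\Psi_Y(g_\kappa)|\leq0.
\end{equation}

Let $\varphi$ be as in (\ref{Test}), with $a=\deg P$. Let $P'$ and $P''$ be generic sections of the basic forms $a\omega+\ddc\varphi$ and $a\omega$. We also allow $\varphi=\log\lambda_P$ for any nonzero $P$, and in that case we take $P'=P$. Put $Y_n'=f^n_*(V\cdot\dv P')$ and $Y_n''=f^n_*(V\cdot\dv P'')$. The pullback of $I$ by $f^n:V\to\PP^N$ is proper and generically finite over the space of matrices. The norm of $P'/P''$ is the rational function
\begin{equation*}
\Ncal(g)=\prod_{x\in V\cdot f^{n*}g^*H}P'(x)/P''(x),
\end{equation*}
where points are counted with multiplicity. By \cite{Fulton} Prop.~1.4, it is a constant multiple of $\Psi_{Y_n'}/\Psi_{Y_n''}$. By Lemma~\ref{SectionLem}, $\int\varphi\,d\sigma_n(g_\kappa)=d^{-pn}\log|\Ncal(g_\kappa)|$ for $\kappa\neq0$. Therefore
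\begin{equation}\label{Jensen}
\int\varphi\,d\sigma_n(g_\kappa)-\int\varphi\,d\sigma_n(g_1)=d^{-pn}\big(\log|\Psi_{Y_n'}(g_\kappa)|-\log|\Psi_{Y_n''}(g_\kappa)|\big).
\end{equation}

\begin{lem}\label{GenericLem}
We have $\sigma_n(g_1)=\deg(H)\,\Omega\wedge T_n^p$.
\end{lem}
\begin{proof}
Let $g_*=\xi'\pi\xi''$, where $\xi'$ and $\xi''$ are generic matrices and $\pi$ is a coordinate projection of rank $p+1$. The image of $g_*$ is a generic $p$-plane, which meets $H$ in $\deg H$ points. So the fiber $g_*^*H$ of $I$ over $g_*$ is a sum of $\deg H$ linear spaces, each cut out by $p$ generic linear forms. The same description applies over the residue field. There it shows that the reduction of $g_*$ carries no point of the reduction of $Y_n'$ or $Y_n''$ into the reduction of $\hat H$, since these cycles have dimension $p-1$.

It follows that $\Psi_{Y_n'}$ and $\Psi_{Y_n''}$ have no zero $g$ with $\|g-g_*\|<1$. Every zero of the reduction of a polynomial of norm $1$ lifts to a zero of the polynomial, so both have absolute value $1$ at $g_*$. Hence $|\Ncal(g_1)|=|\Ncal(g_*)|$. The fiber over $g_*$ is finite, and $P'/P''$ is a unit along it, so the product formula for $\Ncal$ holds at $g_*$ by specialization. Applying Lemma~\ref{SectionLem} to each of the linear spaces gives
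\begin{equation*}
\log|\Ncal(g_*)|=\deg H\int\varphi\,\Omega\wedge f^{n*}\omega^p
\end{equation*}
for all functions (\ref{Test}). These functions determine the measure.
\end{proof}

\subsection{} In the next two lemmas $A\geq1$ is fixed, $R=Ad^n$, and $g=g_\kappa$ with $|\kappa|=e^{-R}$. Thus $g$ depends on $n$.

\begin{lem}\label{MiddleLem}
For every function (\ref{Test}), we have $\int\varphi\,d\sigma_n(g)\to\deg(H)\int\varphi\,\Omega\wedge T^p$.
\end{lem}
\begin{proof}
By (\ref{Jensen}) and Lemma~\ref{GenericLem}, it is enough to prove that $\log|\Psi_{Y_n}(g)|=o(d^{pn})$, where $Y_n=f^n_*Y$ and $Y$ is a generic cycle of any product of $N-k$ basic forms.

The definition of $\Psi_{Y_n}$ extends multiplicatively to effective cycles $H$, and by Gauss's lemma this respects the normalization. Every factor has absolute value at most $1$ at $g$. We may therefore replace $H$ by an admissible complete intersection $Z=\dv Q_1\cdots\dv Q_p$ through it. Let $a$ be the degree of the $Q_\ell$, and use them to define $u_Z$. Then $\Psi_{Y_n}(g)$ is a constant multiple of the resultant $\Res_{Y_n}(Q_1\circ g,\dots,Q_p\circ g)$.

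The absolute value of the resultant does not change if its arguments are replaced by $p$ generic linear combinations of them. Exchange these one at a time for generic sections of $a\omega$. By Poisson's product formula and Lemma~\ref{SectionLem}, $\log|\Res_{Y_n}(Q\circ g)|$ is then a constant plus
\begin{equation*}
\mathcal E(g)=\sum_{\ell=0}^k\int u_Z\circ g\ \big(a\omega+\ddc(u_Z\circ g)\big)^\ell\wedge(a\omega)^{k-\ell}\wedge[Y_n].
\end{equation*}
The same holds with $g_1$ in place of $g$, with the same constant. Since $|\Psi_{Y_n}(g_1)|=1$ and $\mathcal E(g_1)\leq0$, we get $0\geq\log|\Psi_{Y_n}(g)|\geq\mathcal E(g)$.

Lemma~\ref{MotionLem}, applied to $Y_n\times\{(1:\kappa)\}$, shows that $\dist(gy,Z)\geq e^{-R}$ on $Y_n$. So $u_Z\circ g\geq-Cd^n$ there, by (\ref{Loj}). For $0<\epsilon<1$, the set $\{u_Z\circ g<-\epsilon d^n\}$ equals $\{u_Z<-\epsilon d^n\}$. By Theorem~\ref{CapThm} and Lemma~\ref{ProductLem} with $c=0$, the measures occurring in $\mathcal E(g)$ give this set mass $o(d^{kn})$. Each has total mass $a^kd^{kn}\deg Y$. Hence
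\begin{equation*}
\mathcal E(g)\geq-pa^k\deg(Y)\,\epsilon d^{pn}-o(d^{pn}).
\end{equation*}
As $\epsilon$ is arbitrary, the lemma follows.
\end{proof}

Let $\Gamma_m$ be the union of the images of the hypersurface $\{J=0\}$ under $f,f^2,\dots,f^m$.

\begin{lem}\label{TailLem}
If $H\not\subset\Gamma_m$, then for all large $n$,
\begin{equation*}
\sigma_n(g)\big(\Pbf^N_K\setminus G_n(R)\big)\leq C\deg(H)\,d^{-m}+C'/A.
\end{equation*}
Here $C$ depends only on $f$ and $\Omega$, and $C'$ does not depend on $A$ or $n$.
\end{lem}
\begin{proof}
Outside $G_n(R)$ we have either $\Jcal_{n-m}\leq-R/8$ or $\Jcal_m\circ f^{n-m}\leq-R/8$.

Apply (\ref{Jensen}) with $\varphi=\log\lambda_{J\circ F^\ell}$. In this case $\deg Y_n'\leq Cd^\ell d^{kn}$. By (\ref{PsiBound}), Lemma~\ref{GenericLem} and (\ref{JacInt}),
\begin{equation*}
\int-\log\lambda_{J\circ F^\ell}\,d\sigma_n(g)\leq C\deg(H)(1+A)d^\ell.
\end{equation*}
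Sum over $\ell<n-m$ and use Markov's inequality. This shows that the first alternative has measure at most $C\deg(H)d^{-m}$.

For the second, choose an integral homogeneous polynomial $\Delta$ which vanishes on $\Gamma_m$ but not identically on $H$. A power of $\Delta\circ F^m$ is divisible by $\prod_{\ell<m}J\circ F^\ell$, so $M\log\lambda_\Delta\circ f^m\leq\Jcal_m+O(1)$ for some $M\geq1$. Put $P=\Delta\circ g\circ F^n$. Since $g$ moves points by at most $e^{-R}$, the second alternative implies $\log\lambda_P\leq-R/(16M)$ for large $n$.

The function $\log\lambda_P$ differs from $\log\lambda_\Delta\circ g\circ f^n$ by at most $C_0d^n\deg\Delta$. By the projection formula and the identity $g^*\omega=\omega$,
\begin{equation*}
d^{-pn}\int\log\lambda_\Delta\circ g\circ f^n\ T_n^{N-p}\wedge[f^{n*}g^*H]=\int\log\lambda_\Delta\ \omega^{N-p}\wedge[H],
\end{equation*}
which is a finite constant. Use (\ref{CLN}) to replace the factors $T_n$, suitably scaled, by those of $\Omega$. As $\deg P=d^n\deg\Delta$, we obtain $\int-\log\lambda_P\,d\sigma_n(g)=O(d^n)$, uniformly in $A$. By Markov's inequality the second alternative has measure at most $C'/A$.
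\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
Fix a function $\varphi$ as in (\ref{Test}) and an integer $m$. Suppose first that $H\not\subset\Gamma_m$. For large $n$, the automorphism $\psi$ of Lemma~\ref{HenselLem} preserves $\varphi$ and $\Omega$. By locality, it carries the restriction of $\sigma_n(g)$ to $G_n(R)$ onto the restriction of $\sigma_n(g_0)$. The two measures have the same total mass, so
\begin{equation*}
\Big|\int\varphi\,d\sigma_n(g)-\int\varphi\,d\sigma_n(g_0)\Big|\leq2\sup|\varphi|\cdot\sigma_n(g)\big(\Pbf^N_K\setminus G_n(R)\big).
\end{equation*}
Apply Lemmas~\ref{MiddleLem} and \ref{TailLem}, and let $A\to\infty$. We obtain
\begin{equation}\label{Almost}
\limsup_n\Big|d^{-pn}\int\varphi\,\Omega\wedge[f^{n*}H]-\deg H\int\varphi\,\Omega\wedge T^p\Big|\leq C\deg(H)\,d^{-m},
\end{equation}
where $C$ depends only on $f$, $\Omega$ and $\varphi$.

Now drop the assumption $H\not\subset\Gamma_m$. By hypothesis, $H$ lies in no exceptional variety other than $\PP^N$. Apply Lemma~\ref{OrbitLem}(i) to a very general point of $H$. It gives an integer $j$ such that the components of $f^{-j}(H)$ contained in $\Gamma_m$ have total weight at most $d^{-m}$. The other components are $(p-1)$-admissible, so each satisfies (\ref{Almost}). Add these estimates with the coefficients of the cycle $d^{-pj}f^{j*}H$, and bound the contribution of the remaining components by their mass. We find that (\ref{Almost}) holds for $H$ itself, with a larger constant $C$ which is still independent of $m$. Letting $m\to\infty$ completes the proof.
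\end{proof}

\noindent
{\em Remark.} The observation behind (\ref{PsiBound}) and (\ref{Jensen}) is that the dependence on the position of $H$ has degree $O(d^{(p-1)n})$, while the mass has order $d^{pn}$. Russakovskii and Shiffman \cite{RS} used this over $\CC$ to prove equidistribution outside a pluripolar set of parameters.

\section{Heights of Preimages over Function Fields}\label{HeightSect}

\subsection{} Let $L$ be the function field of a smooth projective curve over an algebraically closed field. Let $f$ be an endomorphism of $\PP^N$ over $L$ of degree $d\geq2$, with $d\neq0$ in $L$. Write $\bar\Ocal$ and $\bar\Ocal_f$ for $\Ocal(1)$ with its standard and its canonical adelic metric; see \cite{Gubler} for their intersection theory. A cycle $Z$ of dimension $q$ has a naive height $h(Z)=(\bar\Ocal^{q+1}\cdot Z)$, which is the height of its Chow form, and a canonical height $\hat h(Z)=(\bar\Ocal_f^{q+1}\cdot Z)$.

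\begin{cor}
Let $H$ be an effective cycle over $L$ of codimension $p\geq1$ and dimension $q=N-p$, which meets every exceptional variety over $\bar L$ properly. Then
\begin{equation*}
\lim_{n\to\infty}d^{-pn}h(f^{n*}H)=\deg(H)\,\big(\bar\Ocal_f^{\,p}\cdot\bar\Ocal^{\,q+1}\big).
\end{equation*}
\end{cor}
\begin{proof}
For each place $v$, let $K_v$ be the completed algebraic closure of $L_v$. The exceptional varieties over $K_v$ are finite in number and are permuted by the automorphisms of $K_v$ over $\bar L$, so they are defined over $\bar L$. Theorem~\ref{MainThm} therefore applies at every place. Write $T_v=\omega+\ddc\gamma_v$, where $\gamma_v=0$ for all but finitely many $v$. The formula for a change of metric gives
\begin{equation*}
h(Z)-\hat h(Z)=-\sum_v\sum_{\ell=0}^q\int\gamma_v\,\omega^\ell\wedge T_v^{q-\ell}\wedge[Z].
\end{equation*}
Take $Z=f^{n*}H$ and divide by $d^{pn}$. By the projection formula, $\hat h(f^{n*}H)=d^{(p-1)n}\hat h(H)$, so this term disappears in the limit. By Theorem~\ref{MainThm} and the same formula for a change of metric, the right side tends to $\deg H$ times $(\bar\Ocal_f^{\,p}\cdot\bar\Ocal^{\,q+1})-(\bar\Ocal_f^{\,N+1})$. The last intersection number is zero, again by the projection formula.
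\end{proof}

\end{document}
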